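\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
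\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Uniform Bounds for Tangent Vectors and Jets of Adjoint Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 14C20, 14F18. Secondary: 13H15, 14E20, 14J30.}
\keywords{Adjoint linear systems, Fujita's very ampleness conjecture, jets, multiplier ideals, multiplicities}

\begin{abstract}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n\ge2$. We prove that for $m\ge 4n^2$ the morphism given by $|K_X+mL|$ has differential of rank at least two at every point. On a threefold, and for $m\geq18$, at most one tangent direction at any point can therefore fail to be separated. More generally, for $m\ge4n^2s^3$ the sections of $K_X+mL$ span at least $\binom{s+2}{2}$ independent $s$-jets at every point.

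\noindent
The main tool is a bound for the multiplicity of a subvariety along which a multiplier ideal jumps, in terms of the number of generators of that ideal. The results are a partial answer to the uniform version of Fujita's very ampleness conjecture, which we do not settle.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$ and let $L$ be an ample line bundle. We write $\Phi_m$ for the map given by the adjoint system $|K_X+mL|$. On a curve, $\Phi_m$ is a morphism for $m\ge2$ and an embedding for $m\ge3$. On a surface, Reider's theorem \cite{Rei88} gives the same conclusions for $m\ge3$ and $m\ge4$. Fujita conjectured that the thresholds are $n+1$ and $n+2$ in general, see \cite{Fuj87}, \cite{Fuj94}.

In higher dimension, the two halves of the conjecture have fared very differently. Angehrn and Siu \cite{AS95} proved freeness and separation of points with bounds quadratic in $n$. Han \cite{Han26} has recently made both bounds linear, and the preprint \cite{OAI26} proves freeness for $m\ge n+1$.

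Much less is known about tangent vectors. Demailly \cite{Dem93} and Siu \cite{Siu96} showed that $2K_X+mL$ is very ample once $m$ exceeds a constant depending on $n$, but their arguments need the second copy of $K_X$. For $K_X+mL$ no such constant is known, even for threefolds, where the difficulty was pointed out by Fujita \cite{Fuj94}. The standard criterion \cite[Theorem 5.1.17]{Laz04} gives a bound in terms of the Seshadri constant of $L$. This suffices at very general points, but at special points the Seshadri constant can be arbitrarily small, as Miranda's examples show \cite[Example 5.2.1]{Laz04}.

To our knowledge, for $n\ge3$ it was not known whether a bound depending only on $n$ can prevent the differential of $\Phi_m$ from being zero at some point. We show that it can.

\begin{letterthm}[Corollary \ref{cor-rank}]\label{thmA}
Let $X$ be a smooth projective variety of dimension $n\ge2$, let $L$ be an ample line bundle and let $m\ge4n^2$. Then the differential of the morphism $\Phi_m$ has rank at least $2$ at every point of $X$. Every point lies on two smooth members of $|K_X+mL|$ which meet transversally.

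If $n=3$, the same holds for $m\ge18$. In particular, at each point of a threefold, $|K_X+mL|$ then separates all tangent directions with at most one exception.
\end{letterthm}

This is the first case of a statement about jets of any order: at every point, the adjoint system has at least as many independent jets as there are on a smooth surface.

\begin{letterthm}[Theorem \ref{thm-jets} and Remark \ref{rmk-constant}]\label{thmB}
Let $X$ and $L$ be as above, let $P$ be a nef line bundle, and let $s\ge1$ and $m\ge4n^2s^3$. Then for every $x\in X$ the evaluation map
\[
H^0(X,K_X+mL+P)\longrightarrow \cO_X(K_X+mL+P)\otimes\cO_X/\fm_x^{s+1}
\]
has rank at least $\binom{s+2}{2}$.
\end{letterthm}

No assumption is made on $K_X$, on the sections of $L$ or on its Seshadri constants. We stress that these results fall short of very ampleness when $n\ge3$: that would require rank $n$ in Theorem \ref{thmA}. Remark \ref{rmk-limit} explains where the argument stops.

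\medskip

The proof follows the familiar plan of cutting down the support of a multiplier ideal, as in \cite{AS95} and \cite{Hel97}. For freeness one only meets the first jump of the multiplier ideal, from $\cO_X$ to the ideal of a log canonical centre $W$. Helmke \cite[Theorem 4.3]{Hel97} bounded the multiplicity of $W$, and this controls the cost of cutting it down. For jets one has to pass later jumps $J\subsetneq J^-$, and the support of $J^-/J$ can have arbitrarily large multiplicity. We use the following substitute.

\begin{letterthm}[Proposition \ref{prop-mult}]\label{thmC}
Let $J\subsetneq J^-$ be a simple jump of multiplier ideals at $x$, in the sense of Definition \ref{def-jump}. If the support $W$ of $J^-/J$ has dimension $d\ge1$, then
\[
\mult_xW\le\mu(J^-_x)\binom{n-1}{d-1},
\]
where $\mu$ denotes the minimal number of generators.
\end{letterthm}

For $J^-=\cO_X$ this is a form of Helmke's bound. The idea of deducing such an estimate from a Brian\c con--Skoda theorem is the one used by Huneke and Watanabe \cite{HW15} for $F$-rational rings. To apply Theorem \ref{thmC}, we keep track of all the missing jets at once, instead of trying to produce a prescribed one. If the adjoint system has too few jets at $x$, then an ideal which supplies all the missing ones has small colength modulo $\fm_x^{s+1}$, and so it has few generators.

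\medskip

The sections are organized as follows.

\smallskip

In Section \ref{sec-prelim}, we fix notation for multiplier ideals and define simple jumps.

In Section \ref{sec-centres}, we prove Theorem \ref{thmC} and show how to cut down the support of a jump.

In Section \ref{sec-jets}, we bound the number of generators and prove Theorems \ref{thmA} and \ref{thmB}.

In Section \ref{sec-examples}, we examine a family of abelian covers, which shows that the dependence on $s$ cannot be linear, and we discuss the limits of the method.

\section{Multiplier Ideals and Their Jumps}\label{sec-prelim}

Throughout, $X$ is a smooth connected complex projective variety of dimension $n\ge2$, $L$ is an ample line bundle and $x\in X$ is a closed point. We put $R:=\cO_{X,x}$ and write $\fm$ both for the ideal sheaf of $x$ and for the maximal ideal of $R$.

\subsection{Boundaries and Vanishing Theorems}

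\begin{definition}
A \emph{boundary} is a formal product $\ba=\fa_1^{c_1}\cdots\fa_r^{c_r}$ of non-zero coherent ideals $\fa_i\subset\cO_X$ with exponents $c_i\in\QQ_{\ge0}$. Its \emph{cost} is
\[
c(\ba):=\sum_i c_i\ell_i,
\]
where $\ell_i$ is the least positive integer such that $\fa_i\otimes L^{\otimes\ell_i}$ is globally generated.
\end{definition}

All log resolutions are projective. If $\pi\colon Y\to X$ is a log resolution of $\ba$ and $\fa_i\cO_Y=\cO_Y(-F_i)$, we call $\Delta_Y:=\sum c_iF_i$ the \emph{divisor of $\ba$} on $Y$. Note that $-\Delta_Y$ is $\pi$-nef. The multiplier ideal
\[
\cJ(\ba):=\pi_*\cO_Y(K_{Y/X}-\lfloor\Delta_Y\rfloor)
\]
does not depend on $\pi$, see \cite[Section 9.2]{Laz04}.

Let $\fg$ be a further non-zero ideal. The ideals $\cJ(\ba\fg^t)$ decrease with $t$ and agree with $\cJ(\ba)$ outside the zero locus of $\fg$. On a bounded interval they change at finitely many values of $t$, all rational, and $\cJ(\ba\fg^{t+\varepsilon})=\cJ(\ba\fg^t)$ for small $\varepsilon>0$.

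\begin{theorem}[Relative Kawamata--Viehweg vanishing, {\cite[Theorem 1-2-3]{KMM87}}]\label{thm-KV}
Let $g\colon Y\to W$ be a surjective morphism of projective varieties with $Y$ smooth. Let $Q$ be a $g$-nef and $g$-big $\QQ$-divisor whose fractional part has simple normal crossing support. Then $R^ig_*\cO_Y(K_Y+\lceil Q\rceil)=0$ for all $i>0$.
\end{theorem}

\begin{remark}
Taking $g=\pi$ and $Q=-\Delta_Y$, we obtain local vanishing:
\begin{equation}\label{eq-local}
R^1\pi_*\cO_Y(K_{Y/X}-\lfloor\Delta_Y\rfloor)=0.
\end{equation}
If $P$ is a nef line bundle and $m>c(\ba)$ is an integer, then $\pi^*(mL+P)-\Delta_Y$ is nef and big. Taking for $W$ a point, we obtain Nadel vanishing:
\begin{equation}\label{eq-Nadel}
H^1\big(X,\cO_X(K_X+mL+P)\otimes\cJ(\ba)\big)=0.
\end{equation}
\end{remark}

\subsection{Simple Jumps}

\begin{definition}\label{def-jump}
Let $\ba$ be a boundary, $\fg$ a non-zero ideal and $t\in\QQ_{>0}$. Put
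\[
J:=\cJ(\ba\fg^t),\qquad J^-:=\cJ(\ba\fg^{t-\varepsilon})\quad(0<\varepsilon\ll1).
\]
We say that $J\subset J^-$ is a \emph{simple jump at $x$} if $J_x\ne J^-_x$ and there is a log resolution $\pi\colon Y\to X$ of $\ba\fg$ on which the divisors $\Delta_Y$ of $\ba\fg^t$ and $\Gamma_Y$ of $\fg$ satisfy:
\begin{itemize}
\item[(i)] $-\Delta_Y$ is $\pi$-ample;
\item[(ii)] exactly one prime component $E$ of $\Gamma_Y$ has integral coefficient in $\Delta_Y$.
\end{itemize}
The variety $W:=\pi(E)$ is the \emph{centre} of the jump.
\end{definition}

The usual tie-breaking argument makes all jumps simple.

\begin{lemma}\label{lem-tie}
Let $\ba$ be a boundary, $\fg$ a non-zero ideal, $\lambda\in\QQ_{>0}$ and $\eta>0$. There is a boundary $\ba'$ such that
\[
c(\ba')<c(\ba)+\eta,\qquad \cJ(\ba')=\cJ(\ba),\qquad\cJ(\ba'\fg^\lambda)=\cJ(\ba\fg^\lambda),
\]
and such that every $t\in(0,\lambda]$ at which the stalk $\cJ(\ba'\fg^t)_x$ changes gives a simple jump at $x$.
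\end{lemma}

\begin{proof}
Take a log resolution $\pi\colon Y\to X$ of $\ba\fg$ which is a composition of blow-ups with smooth centres. Let $\sum a_iG_i$ and $\sum\gamma_iG_i$ be the divisors of $\ba$ and $\fg$, where $\sum G_i$ is a simple normal crossing divisor containing all exceptional divisors.

Some effective exceptional divisor has $\pi$-ample negative, and relative ampleness is an open condition. Hence there is a divisor $\Theta=\sum\theta_iG_i$ with positive integral coefficients such that $-\Theta$ is $\pi$-very ample and the ratios $\theta_i/\gamma_i$, for $\gamma_i>0$, are pairwise distinct. The ideal $\fc:=\pi_*\cO_Y(-\Theta)$ satisfies $\fc\cO_Y=\cO_Y(-\Theta)$.

Put $\ba':=\ba\fc^\delta$ with $\delta\in(0,1)$ rational. The three displayed conditions hold for small $\delta$, and (i) holds for every $t$. Suppose that two components $G_i,G_j$ of $\Gamma_Y$ have integral coefficients $p,q$ for the same $t\in(0,\lambda]$. Then
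\[
\frac{p-a_i-\delta\theta_i}{\gamma_i}=\frac{q-a_j-\delta\theta_j}{\gamma_j}.
\]
Since $p$ and $q$ are bounded, this happens for only finitely many $\delta$, which we avoid. Finally, the multiplier ideal can change at $t$ only if some component of $\Gamma_Y$ has integral coefficient. This gives (ii).
\end{proof}

\section{The Centre of a Simple Jump}\label{sec-centres}

In this section we fix a simple jump $J\subset J^-$ at $x$ and keep the notation of Definition \ref{def-jump}. By (ii),
\[
J^-=\pi_*\cO_Y(N),\qquad N:=K_{Y/X}-\lfloor\Delta_Y\rfloor+E.
\]

Let $\nu\colon Y'\to Y$ be any birational morphism such that $\pi':=\pi\circ\nu$ is a log resolution of $\ba\fg\fm$. Let $E'$ be the strict transform of $E$, let $g\colon E'\to W$ be the induced morphism, and put
\[
\Delta_{Y'}:=\nu^*\Delta_Y,\qquad N':=K_{Y'/X}-\lfloor\Delta_{Y'}\rfloor+E',\qquad\fm\cO_{Y'}=\cO_{Y'}(-F).
\]
For integers $j\ge0$ we define sheaves on $W$ by
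\[
\cM_j:=g_*\cO_{E'}(N'-jF).
\]
The next two lemmas hold for every choice of $Y'$.

\begin{lemma}\label{lem-quotient}
We have $J^-=\pi'_*\cO_{Y'}(N')$, and restriction to $E'$ induces an isomorphism $J^-/J\cong\cM_0$. In particular, $J^-/J$ is a non-zero torsion-free $\cO_W$-module, its support is $W$, and $x\in W$.
\end{lemma}

\begin{proof}
We compute
\[
N'-\nu^*N=K_{Y'/Y}+E'-\big\lfloor\nu^*(E+\{\Delta_Y\})\big\rfloor.
\]
The pair $(Y,E+\{\Delta_Y\})$ has simple normal crossings and $E$ is its only component with coefficient one. So it is purely log terminal, and the displayed divisor is effective and $\nu$-exceptional. Hence $\pi'_*\cO_{Y'}(N')=J^-$.

Now push forward the sequence
\[
0\to\cO_{Y'}(N'-E')\to\cO_{Y'}(N')\to\cO_{E'}(N')\to0.
\]
The first term has direct image $J$, and its $R^1\pi'_*$ vanishes by \eqref{eq-local}. Thus $J^-/J\cong\cM_0$. This sheaf is torsion-free on $W$ because $E'$ is irreducible and dominates $W$. Its stalk at $x$ is non-zero by assumption.
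\end{proof}

For the rest of the section we assume $d:=\dim W\ge1$. Then $E'$ is not a component of $F$, so
\[
\cM_0\supset\cM_1\supset\cM_2\supset\cdots\qquad\text{and}\qquad\fm^j\cM_0\subset\cM_j.
\]
We write $M_j$ for the stalk of $\cM_j$ at $x$.

\subsection{The Multiplicity of the Centre}

Let $y_1,\dots,y_d$ be general linear combinations of a regular system of parameters of $R$, and put $\fq:=(y_1,\dots,y_d)$. Then $R/\fq$ is regular of dimension $n-d$. Moreover, $\fq\cO_{W,x}$ is a reduction of the maximal ideal of $\cO_{W,x}$, so its Hilbert--Samuel multiplicity is $\mult_xW$, see \cite[Theorems 14.13 and 14.14]{Mat86}.

The following is a version of Skoda's theorem. We use the Koszul complex argument of \cite[Section 9.6]{Laz04}.

\begin{lemma}\label{lem-Skoda}
For every $j\ge d$ we have $M_j=\fq M_{j-1}$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq-acyclic}
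R^ig_*\cO_{E'}(N'-kF)=0\qquad\text{for } i>0,\ k\ge0.
\end{equation}
Put $Q:=(-\Delta_{Y'}-kF)|_{E'}$, where $E'|_{E'}$ is represented by an integral divisor. The coefficient of $E'$ in $\Delta_{Y'}$ is an integer, and $\Delta_{Y'}$ has simple normal crossing support. Therefore the fractional part of $Q$ has simple normal crossing support, and adjunction gives
\[
(N'-kF)|_{E'}\sim K_{E'}+\lceil Q\rceil-g^*(K_X|_W).
\]
By (i), the class $-\Delta_Y|_E$ is ample over $W$. Its pullback under the birational morphism $E'\to E$ is $g$-nef and $g$-big. Since $-F$ is $\pi'$-nef, $Q$ is $g$-nef and $g$-big as well. So \eqref{eq-acyclic} follows from Theorem \ref{thm-KV}.

On a neighbourhood $U$ of $x$ in $W$ we have $\fm^{r+1}\cO_U=\fq\fm^r\cO_U$ for some $r$. Pull this back to $E'$ and cancel the invertible ideal $\fm^r\cO_{E'}$. It follows that $y_1,\dots,y_d$ generate $\cO_{E'}(-F)$ over $U$. Hence the Koszul complex
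\[
0\to\cO_{E'}(N'-(j-d)F)\to\cdots\to\cO_{E'}(N'-(j-1)F)^{\oplus d}\to\cO_{E'}(N'-jF)\to0
\]
is exact over $U$. For $j\ge d$ all its terms satisfy \eqref{eq-acyclic}, so it stays exact after applying $g_*$. The surjectivity of the last map is the assertion.
\end{proof}

\begin{proposition}\label{prop-mult}
The centre of a simple jump at $x$ satisfies
\[
\mult_xW\le\mu(J^-_x)\binom{n-1}{d-1}.
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem-Skoda} gives $\fm^dM_0\subset M_d\subset\fq M_0$. So $M_0/\fq M_0$ is a module over the ring $R/(\fq+\fm^d)$, which has length $\binom{n-1}{d-1}$. By Lemma \ref{lem-quotient}, $M_0$ is generated by $\mu(J^-_x)$ elements and has rank at least one over the domain $\cO_{W,x}$. Using \cite[Theorems 14.8 and 14.10]{Mat86}, we conclude
\[
\mult_xW=e(\fq;\cO_{W,x})\le e(\fq;M_0)\le\len(M_0/\fq M_0)\le\mu(J^-_x)\binom{n-1}{d-1}.\qedhere
\]
\end{proof}

\subsection{Cutting Down the Centre}

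\begin{proposition}\label{prop-cut}
Let $s\ge0$ be an integer and let $\gamma>(d+s)(\mult_xW)^{1/d}$. There exist a non-zero ideal $\fb$ and rational numbers $\lambda>0$ and $0<\varepsilon<t$ such that:
\begin{itemize}
\item[(a)] $c(\fb^\lambda)<\gamma$;
\item[(b)] the zero locus of $\fb$ is a proper closed subset of $W$;
\item[(c)] $\cJ(\ba\fg^{t-\varepsilon})=J^-$ and $\cJ(\ba\fg^{t-\varepsilon}\fb^\lambda)_x\subset J_x+\fm^{s+1}$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $j:=d+s$. Choose rational numbers $\kappa>(\mult_xW)^{1/d}$ and $u>j$ with $\kappa u<\gamma$. Let $k$ be a large integer such that $\ell:=\kappa k$ is an integer. Since $L^d\cdot W\ge1$, asymptotic Riemann--Roch gives
\[
h^0(W,\ell L|_W)>\len(\cO_W/\fm^k\cO_W).
\]
So there is a non-zero section of $\fm^k\cO_W\otimes L^{\otimes\ell}$. For $k$ large it lifts to some $\sigma\in H^0(X,\ell L)$, and $I_W\otimes L^{\otimes\ell}$ is globally generated. Put
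\[
\fb:=I_W+(\sigma),\qquad\lambda:=u/k.
\]
Then $\fb\otimes L^{\otimes\ell}$ is globally generated, so $c(\fb^\lambda)\le\kappa u$. This proves (a), and (b) is clear.

For (c), choose $Y'$ to be a log resolution of $\fb$ too, and write $\fb\cO_{Y'}=\cO_{Y'}(-B)$. By (b), $E'$ is not a component of $B$. Since $\fb\cO_W\subset\fm^k\cO_W$, we have $B|_{E'}\ge kF|_{E'}$. The divisor $E'+B+F$ has simple normal crossing support, so
\[
\ord_GB\ge k\ord_GF
\]
for every component $G$ of $F$ which meets $E'$. As $\lambda k>j$, we can choose $\varepsilon>0$ so small that $\cJ(\ba\fg^{t-\varepsilon})=J^-$ and that, for all these $G$,
\begin{equation}\label{eq-order}
\ord_G(\lambda B-\varepsilon\nu^*\Gamma_Y)\ge j\ord_GF.
\end{equation}

Let $f\in\cJ(\ba\fg^{t-\varepsilon}\fb^\lambda)_x$. Then $f\in J^-_x$, so $f$ is a section of $\cO_{Y'}(N')$ over a neighbourhood of $x$ by Lemma \ref{lem-quotient}. For $G$ as above, the definition of the multiplier ideal and \eqref{eq-order} give
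\[
\ord_Gf+\ord_GK_{Y'/X}\ge\lfloor\ord_G\Delta_{Y'}\rfloor+j\ord_GF.
\]
Thus, in a neighbourhood of $E'$, the function $f$ is a section of $\cO_{Y'}(N'-jF)$. In other words, its class in $M_0=J^-_x/J_x$ lies in $M_j$. By Lemma \ref{lem-Skoda},
\[
M_j=\fq^{s+1}M_{d-1}\subset\fm^{s+1}M_0.
\]
Therefore $f\in J_x+\fm^{s+1}$.
\end{proof}

\section{Jets of Adjoint Linear Systems}\label{sec-jets}

\subsection{Ideals with Few Generators}

We need one case of Green's hyperplane restriction theorem, see \cite{Gre89} or \cite[Theorem 4.2.12]{BH98}. It says that if $B$ is a standard graded $\CC$-algebra and $\dim B_j\le j$ for some $j\ge1$, then $B_j=yB_{j-1}$ for a general $y\in B_1$.

\begin{lemma}\label{lem-generators}
Let $s\ge1$ and let $I\subset R$ be an ideal such that
\[
\dim_\CC R/(I+\fm^{s+1})<\binom{s+2}{2}.
\]
Then $\mu(I)\le ns^2$.
\end{lemma}

\begin{proof}
The claim is clear for $I=R$ and $I=\fm$, so we exclude these cases. Put $A:=R/I$ and let $B$ be its associated graded ring. We have $\dim B_0=1$ and
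\[
\sum_{j=0}^s\dim B_j<\sum_{j=0}^s(j+1).
\]
Hence $\dim B_j\le j$ for some $1\le j\le s$. Let $y$ be a general linear combination of a regular system of parameters of $R$. By Green's theorem and Nakayama's lemma, $\fm^jA\subset yA$. Moreover, $y\notin I+\fm^2$ because $I\neq\fm$. It follows that
\[
l:=\len(A/yA)\le\dim_\CC R/(I+\fm^{s+1})-1\le\binom{s+2}{2}-2\le s^2.
\]

Let $\overline I$ be the image of $I$ in the regular local ring $\overline R:=R/yR$. There is an exact sequence
\[
0\to(0:_Ay)\to I/yI\to\overline I\to0.
\]
The Koszul resolution of $\CC$ over $\overline R$ shows that
\[
\mu(\overline I)=\dim\Tor_1^{\overline R}(A/yA,\CC)\le(n-1)l.
\]
Next, let $T\subset A$ be the submodule of elements killed by a power of $y$. It has finite length, so $(0:_Ay)=(0:_Ty)$ has the same length as $T/yT$. Since $y$ is a non-zero-divisor on $A/T$, the module $T/yT$ embeds in $A/yA$. Thus $\len(0:_Ay)\le l$. Altogether, $\mu(I)=\mu(I/yI)\le nl\le ns^2$.
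\end{proof}

\subsection{The Main Theorem}

For $s\ge1$ and $1\le d\le n-1$ we put
\[
\gamma_d:=(d+s)\left(ns^2\binom{n-1}{d-1}\right)^{1/d},\qquad C(n,s):=n+s+\sum_{d=1}^{n-1}\gamma_d.
\]

\begin{remark}\label{rmk-constant}
We have $C(n,s)<4n^2s^3$. Indeed,
\[
n\binom{n-1}{d-1}\le\frac{d\,n^d}{d!}\qquad\text{and}\qquad\frac{(d+1)^d}{d!}=\prod_{k=1}^d\Big(1+\frac1k\Big)^k\le e^d.
\]
Since $d+s\le s(d+1)$ and $d^{1/d}\le3^{1/3}$, we get $\gamma_d\le3^{1/3}e\,ns^3<4ns^3$. Also $n+s<4ns^3$. For threefolds and $s=1$ the exact value is $C(3,1)=10+3\sqrt6<18$.
\end{remark}

\begin{theorem}\label{thm-jets}
Let $P$ be a nef line bundle, let $s\ge1$ and let $m>C(n,s)$ be an integer. Put $D:=K_X+mL+P$. Then for every $x\in X$ the evaluation map
\[
H^0(X,D)\to\cO_X(D)\otimes\cO_X/\fm^{s+1}
\]
has rank at least $\binom{s+2}{2}$.
\end{theorem}

\begin{proof}
Trivialize $D$ near $x$ and let $S\subset R$ be the vector space of germs of its global sections. Suppose that the image of $S$ in $R/\fm^{s+1}$ has dimension less than $\binom{s+2}{2}$. We call an ideal sheaf $I$ \emph{large} if
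\[
I_x+S+\fm^{s+1}=R.
\]
This notion has the following properties.
\begin{itemize}
\item[(L1)] The ideal $\cO_X$ is large. The ideal $\fm^{s+1}$ is not, because $n\ge2$ gives $\dim R/\fm^{s+1}\ge\binom{s+2}{2}$.
\item[(L2)] If $I'$ is large and $I'_x\subset I_x+S+\fm^{s+1}$, then $I$ is large.
\item[(L3)] If $I$ is large, then $\mu(I_x)\le ns^2$. Indeed, $S$ surjects onto $R/(I_x+\fm^{s+1})$, so Lemma \ref{lem-generators} applies.
\end{itemize}
For $0\le d\le n-1$ put $c_d:=n+s+\sum_{i=d+1}^{n-1}\gamma_i$, so that $c_0=C(n,s)$.

\begin{claim}
Let $0\le d\le n-1$ and $c>c_d$. There exist a boundary $\ba$, a non-zero ideal $\fg$ and $\lambda\in\QQ_{>0}$ such that:
\begin{itemize}
\item[(1)] $c(\ba\fg^\lambda)<c$;
\item[(2)] $\cJ(\ba)$ is large and $\cJ(\ba\fg^\lambda)$ is not;
\item[(3)] the support of $\cJ(\ba)/\cJ(\ba\fg^\lambda)$ has dimension at most $d$.
\end{itemize}
\end{claim}

\begin{proof}[Proof of the Claim]
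We use descending induction on $d$.

Let $d=n-1$. Since $L^n\ge1$, there are positive integers $k,\ell$ with $(n+s)\ell/k<c$ and a non-zero section $\sigma$ of $\fm^k\otimes L^{\otimes\ell}$. Take $\ba$ to be the empty product, $\fg:=(\sigma)$ and $\lambda:=(n+s)/k$. The exceptional divisor of the blow-up of $x$ shows that $\cJ(\fg^\lambda)\subset\fm^{s+1}$. So (2) follows from (L1) and (L2), while (1) and (3) are clear.

Assume now that the Claim holds for some $d\ge1$, and let $c>c_{d-1}=c_d+\gamma_d$. Write $c=c'+\gamma$ with $c'>c_d$ and $\gamma>\gamma_d$, and take $(\ba,\fg,\lambda)$ for $d$ and $c'$. By Lemma \ref{lem-tie}, we may assume that every change of $\cJ(\ba\fg^t)_x$ with $t\in(0,\lambda]$ is a simple jump.

Let $t\in(0,\lambda]$ be the smallest number for which $\cJ(\ba\fg^t)$ is not large. We obtain a simple jump $J\subset J^-$ at $x$ in which $J^-$ is large and $J$ is not. Its centre $W$ is the support of $J^-/J$ by Lemma \ref{lem-quotient}. This sheaf is a subquotient of $\cJ(\ba)/\cJ(\ba\fg^\lambda)$, so $\dim W\le d$.

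If $\dim W<d$, then the triple $(\ba\fg^{t-\varepsilon},\fg,\varepsilon)$ satisfies the Claim for $d-1$ when $\varepsilon$ is small.

If $\dim W=d$, then (L3) and Proposition \ref{prop-mult} give
\[
(d+s)(\mult_xW)^{1/d}\le\gamma_d<\gamma.
\]
Let $\fb$, $\lambda'$ and $\varepsilon$ be provided by Proposition \ref{prop-cut}, and consider the triple $(\ba\fg^{t-\varepsilon},\fb,\lambda')$. Its total cost is less than $c'+\gamma=c$ by (a). By (c), the ideal $\cJ(\ba\fg^{t-\varepsilon})=J^-$ is large. The ideal $\cJ(\ba\fg^{t-\varepsilon}\fb^{\lambda'})$ is not large, since otherwise (c) and (L2) would make $J$ large. Finally, the two ideals agree outside the zero locus of $\fb$, which has dimension at most $d-1$ by (b).
\end{proof}

Apply the Claim with $d=0$ and $c=m$. The sheaf $\mathcal Q:=\cJ(\ba)/\cJ(\ba\fg^\lambda)$ has finite support. By \eqref{eq-Nadel} applied to $\ba\fg^\lambda$, the map
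\[
H^0\big(X,\cO_X(D)\otimes\cJ(\ba)\big)\to H^0\big(X,\cO_X(D)\otimes\mathcal Q\big)
\]
is surjective. The target contains the stalk $\mathcal Q_x$ as a direct summand, so
\[
\cJ(\ba)_x\subset\cJ(\ba\fg^\lambda)_x+S.
\]
By (L2), the ideal $\cJ(\ba\fg^\lambda)$ is large. This contradicts (2).
\end{proof}

\begin{corollary}\label{cor-rank}
Assume that $m\ge4n^2$, or that $n=3$ and $m\ge18$. Then $\Phi_m$ is an injective morphism whose differential has rank at least $2$ at every point. Every point of $X$ lies on two smooth members of $|K_X+mL|$ which meet transversally.
\end{corollary}

\begin{proof}
By \cite{AS95}, the system $|K_X+mL|$ is free and separates any two distinct points if $m\ge(n^2+3n+2)/2$. Our assumptions imply this inequality. By Remark \ref{rmk-constant}, they also imply $m>C(n,1)$.

Fix $x\in X$. By Theorem \ref{thm-jets}, the $1$-jets at $x$ of global sections span a space of dimension at least $3$. Hence there are two sections which vanish at $x$ and have linearly independent differentials there. This proves the statement on the rank. It also shows that two general members through $x$ are smooth and transversal at $x$. The system of members through $x$ has no other base point, so Bertini's theorem gives smoothness and transversality elsewhere.
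\end{proof}

\section{Examples and Further Remarks}\label{sec-examples}

\subsection{A Family of Abelian Covers}

The following surfaces contain curves of the kind found in Miranda's examples, and their adjoint systems are explicit. Let $a\ge2$ and $b:=a+1$. In $\PP(1,1,b,a)$, with coordinates $x_0,x_1,y,z$, consider
\[
X_a:=\big\{y^a-z^b=x_1(x_0^{ab-1}+x_1^{ab-1})\big\}.
\]
The map $(x_0:x_1:y^a)$ exhibits $X_a$ as an abelian cover of $\PP(1,1,ab)$ with group $\mathbb Z/a\times\mathbb Z/b$. The surface is quasi-smooth and misses the two singular points of the ambient space. So it is smooth, $L:=\cO(1)$ is an ample line bundle on it, and
\[
L^2=1,\qquad K_{X_a}=(a^2-a-3)L.
\]
The sections of $\delta L$ are the restrictions of the weighted forms of degree $\delta$.

At $p:=(1:0:0:0)$ the functions $y,z$ are local coordinates. The curve $C:=\{x_1=0\}$ has $L\cdot C=1$ and has the cusp $y^a=z^b$ at $p$. Thus the Seshadri constant of $L$ at $p$ is at most $1/a$. Products with $\PP^{n-2}$ give the same behaviour in every dimension.

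\begin{proposition}
Let $s\ge2$ and $a:=\lceil(s+1)/2\rceil$. If the sections of $K_{X_a}+mL$ span $\binom{s+2}{2}$ independent $s$-jets at $p$, then
\[
m\ge\left\lfloor\frac{(s+1)^2}{4}\right\rfloor+3.
\]
In particular, the bound in Theorem \ref{thmB} cannot be replaced by one which is linear in $s$.
\end{proposition}

\begin{proof}
The assumption says that every $s$-jet at $p$ comes from a section. So some section $\sigma$ is congruent to $z^s$ modulo $\fm_p^{s+1}$. Parametrize $C\cap\{x_0=1\}$ by $y=u^b$ and $z=u^a$. Elements of $\fm_p^{s+1}$ have order at least $a(s+1)$ in $u$, so $\sigma|_C$ has order exactly $as$. On the other hand, $\sigma|_C$ is a polynomial in $u$ of degree at most $a^2-a-3+m$. Hence $m\ge a(s+1-a)+3$.
\end{proof}

\subsection{The Remaining Directions}

\begin{remark}\label{rmk-limit}
Nothing in Section \ref{sec-centres} restricts the number of jets. The bound $\binom{s+2}{2}$ comes only from Lemma \ref{lem-generators}, and the strict inequality in that lemma cannot be relaxed. For $n=3$ and local coordinates $y_1,y_2,y_3$, the ideal
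\[
I=(y_3)+\fm^w,\qquad w>s,
\]
satisfies $\dim R/(I+\fm^{s+1})=\binom{s+2}{2}$ and needs $w+2$ generators. If an adjoint system on a threefold separates exactly two independent tangent directions at $x$, such ideals can be large. Proposition \ref{prop-mult} then gives no uniform bound on the multiplicity of the centre. Whether the last direction can also be separated with an absolute constant remains open.
\end{remark}

\end{document}
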